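# De-Signing Can Close the Gap: An Exponential Separation between Non-Stoquastic and Stoquastic Adiabatic Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crosson, Albash, Hen and Young gave evidence that a non-stoquastic adiabatic path generically has a smaller spectral gap than its de-signed counterpart, and asked whether non-stoquastic Hamiltonians can improve adiabatic optimization. We settle this question for black-box cost functions, using the path with a random $XX$ catalyst that they studied. We construct a distribution of $n$-bit cost functions on which this path has an inverse polynomial minimum gap for all but a $2^{-\Omega(n)}$ fraction of catalysts, while the de-signed path has gap $2^{-\Omega(n)}$. Every other stoquastic protocol also fails on almost all instances, even with non-local drivers, exponentially many ancillas and cost-dependent matrix elements. A single antiferromagnetic coupler suffices for the separation.

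## 1 Introduction

Quantum adiabatic optimization (QAO) minimizes a cost function by following the ground state of a path of Hamiltonians [2]. Its running time is governed by the smallest spectral gap on the path [3]. The usual paths are *stoquastic*: their off-diagonal entries in the computational basis are real and non-positive [4]. It has long been asked whether this restriction costs anything.

Crosson, Albash, Hen and Young [1] compared each path with its *de-signed* version, in which every off-diagonal entry is replaced by minus its magnitude. They proved gap comparisons for dense random matrices, $X$-diagonal Hamiltonians and signed graph Laplacians. Complete paths were treated numerically, with randomly signed $XX$ catalysts. They concluded that signs generically reduce the gap.

Non-stoquastic catalysts are known to help in some mean-field models [5, 6, 7]. Choi argues for an exponential advantage over transverse-field annealing on structured independent set instances, under assumptions supported by analytical and numerical evidence [8]. These works compare a chosen catalyst with particular stoquastic paths. As Ref. [1] stresses, a different stoquastic path might do equally well.

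Two obstacles stand in the way of excluding *all* stoquastic paths. First, such paths cannot be simulated efficiently by classical black-box algorithms [9, 10]. Even plain transverse-field QAO can achieve an $\exp(n^{\Omega(1)})$ speedup [11, 12]. Second, the standard limitation on gapped stoquastic Hamiltonians is a classical simulation with postselection [4]. This is informative for decision problems such as Forrelation [13, 14], but postselection solves every search problem whose solutions can be checked.

In this work we overcome both obstacles and prove an exponential separation between non-stoquastic QAO and all stoquastic QAO. To our knowledge it is the first such separation. The non-stoquastic path is the one studied in Ref. [1], its signs may be random, and the gap bound holds along the whole interpolation. The same cost functions require $2^{\Omega(n)}$ classical queries.

## 2 Background and Overview

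Write $E_0\le E_1\le\cdots$ for the eigenvalues of a Hamiltonian and call $E_1-E_0$ its gap. For a cost function $V:\{0,1\}^n\to\mathbb R$, the path of Ref. [1] is

$$
H(s)=(1-s)H_D+s(1-s)H_C+sH_P,\qquad 0\le s\le 1, \tag{1}
$$

where

$$
H_D=-\sum_iX_i,\qquad H_C=\sum_{\{i,j\}\in G}\alpha_{ij}X_iX_j,\qquad H_P=\sum_zV(z)|z\rangle\langle z| .
$$

Here $|\alpha_{ij}|\le1$, and the interaction graph $G$ has maximum degree at most a constant $d$. De-signing replaces $\alpha_{ij}$ by $-|\alpha_{ij}|$. The *shifted* path of Ref. [1] replaces it by $(\alpha_{ij}-1)/2$. Throughout, $n$ is sufficiently large and implied constants depend only on $d$.

We compare Eq. (1) with a much larger class of competitors. They act on cost functions bounded by a fixed polynomial in $n$, and they have query access to $V$.

**Definition.** A *sign-free protocol of size $R$*, for an integer $R$, assigns to each cost function $V$ a path $H^V(s)$ on a fixed set of at most $R$ qubits, with the following properties.

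1. Each $H^V(s)$ is stoquastic after conjugation by some diagonal unitary.
2. $\|H^V(s)\|\le R$ and $\|H^V(s)-H^V(s')\|\le R|s-s'|$.
3. For each $s$, each row of $H^V(s)$ is computed by a deterministic algorithm with at most $R$ adaptive queries to $V$ and unlimited running time.
4. $H^V(0)$ does not depend on $V$.

The protocol *solves* $V$ if its gap is at least $1/R$ for all $s$, and measuring the first $n$ qubits of its final ground state gives a minimizer of $V$ with probability at least $1/R$.

Property 1 is the vanishing geometric phase condition [15], which is weaker than stoquasticity. Some restriction like property 3 is necessary, since a rule that reads all of $V$ knows the answer in advance. The definition covers de-signed and shifted paths, dense drivers, nonlinear functions of the cost, and hopping amplitudes that depend on the costs of neighboring strings.

Our results are as follows. (i) Quantum circuits can be encoded in a cost function so that Eq. (1) has an inverse polynomial gap, provided one of a designated set of couplers is antiferromagnetic. The encoding does not need to know which one. (ii) For the cost functions that encode a shifted Forrelation circuit, every sign-free protocol of size $2^{cn}$ fails on almost all instances. (iii) Hence, for both catalyst ensembles of Ref. [1], the fraction of non-stoquastic wins on these instances tends to one, and the wins are by an exponential factor.

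### 2.1 Preliminary Observations

We use two standard facts about a Hermitian block matrix $Q=\begin{pmatrix}A&B\\B^\dagger&D\end{pmatrix}$.

**Observation 1.** *Suppose $D-E>0$. The numbers of eigenvalues of $Q$ below $E$ and equal to $E$ are the numbers of negative and zero eigenvalues of the Schur complement $A-E-B(D-E)^{-1}B^\dagger$. A null vector $\psi$ of the Schur complement extends to the eigenvector $(\psi,-(D-E)^{-1}B^\dagger\psi)$ of $Q$.*

This follows from block Gaussian elimination and Sylvester's law of inertia.

**Observation 2.** *For every $\kappa>0$, $\;Q\ge(A-\|B\|^2/\kappa)\oplus(D-\kappa)$.*

This follows from $2|\langle\psi|B|\phi\rangle|\le\|B\|^2\|\psi\|^2/\kappa+\kappa\|\phi\|^2$.

## 3 Rigorous results

Put $k=\lfloor n/(11000(d+1))\rfloor$. Fix an induced matching $\mathcal M$ of $G$ with at most $k$ edges. That is, the edges of $\mathcal M$ are disjoint, and no other edge of $G$ joins two of their endpoints. Call a catalyst *active* if $\alpha_e\ge1/n$ for at least one $e\in\mathcal M$. Its other coefficients are arbitrary in $[-1,1]$.

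**Theorem 1.** *There are a constant $c>0$ and a distribution $\mathcal P$ of polynomially bounded cost functions with unique minimizers, depending only on $G$ and $\mathcal M$, such that:*

*(a) For every active catalyst and every $V$ in the support of $\mathcal P$, the path (1) has minimum gap at least $1/\mathrm{poly}(n)$.*

*(b) Every sign-free protocol of size at most $2^{cn}$ solves $V\sim\mathcal P$ with probability at most $2^{-cn}$. The same bound holds for the success probability of a randomized classical algorithm making at most $2^{cn}$ queries.*

By the adiabatic theorem [3], part (a) gives a polynomial-time algorithm. We construct the cost functions in Sec. 3.1 and prove the lower bound in Sec. 3.2.

### 3.1 Circuits as cost functions

Consider a circuit $U=U_L\cdots U_1$ on $m$ qubits, with $2\le m\le L\le k$. Each step $U_t$ applies a diagonal $\pm1$ matrix $S_t$ and then a Hadamard gate on one qubit.

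**Theorem 2.** *Let $0<\eta\le1$ and $\xi=\eta n^{-23}$. There are distinct strings $v_x\in\{0,1\}^n$, indexed by $x\in\{0,1\}^m$ and independent of the $S_t$, and a function $V_0:\{0,1\}^n\to[0,n\xi^{-8}]$ vanishing on them, such that:*

*(a) Each value of $V_0$ is computable in polynomial time from at most one entry of one $S_t$.*

*(b) Suppose $|\langle x_*|U|0^m\rangle|\ge\eta$. Let $V$ agree with $V_0$ except that $V(v_{x_*})=-\xi^6$. Then for every active catalyst, the path (1) has minimum gap at least $\xi^7/16$.*

The function $V_0$ confines the walk generated by $H_D$ and $H_C$ to a graph whose ground states are history states of the circuit [16]. We borrow three ideas. Signs are stored in an extra bit that must be held in the state $|-\rangle$, as in Jordan, Gosset and Love [17]. Edges are subdivided to fit into the hypercube, as in Leng et al. [11]. The ground state moves from a well at an entrance vertex to a well at an exit vertex, as in Ref. [10].

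Tunable $XX$ couplings are known to give universal adiabatic computation [18]. Here the driver is fixed and its signs are unknown. The main new ingredient is a gadget that selects $|-\rangle$ under these conditions.

**The graph.** Set $U_t=U_{2L+1-t}^{\mathsf T}$ for $L<t\le2L$, so that $U_{2L}\cdots U_1=I$. For each $t\in\mathbb Z_{2L}$, $x\in\{0,1\}^m$ and $\sigma\in\{0,1\}$, introduce the following *nodes*:

- a *port* $(t,x,\sigma)$;
- *hubs* $(t,x,\sigma;j)$, for $1\le j\le k$;
- *tips* $(t,x,\sigma;j,i)$, for $1\le j\le k$ and $1\le i\le4k$.

A *link* is a path of 14 edges, each with matrix element $-1$. Links have a direction for bookkeeping only. We place a link

- from port $(t-1,x,\sigma)$ to port $(t,y,\sigma')$ whenever $\langle y|U_t|x\rangle=(-1)^{\sigma\oplus\sigma'}/\sqrt2$;
- from each port to each of its $k$ hubs;
- from tip $(t,x,\sigma;j,i)$ to hub $(t,x,\sigma\oplus\delta_{ij};j)$.

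Finally, join tip $(t,x,\sigma;j,i)$ to hub $(t,x,\sigma;j)$ by one edge with matrix element $w_i$. If $e_i$ is the $i$-th edge of $\mathcal M$ then $w_i=s\alpha_{e_i}$, and $w_i=0$ for $i>|\mathcal M|$.

Let $\Gamma$ be the set of all vertices, including those inside links, and let $K$ be the resulting matrix. Write $u$ for the port $(0,0^m,0)$ and $v_x$ for the port $(L,x,0)$.

The matrix $K$ commutes with flipping $\sigma$. In the odd sector the links between ports carry the signs of the circuit. In that sector hub $j$ also sees coupler $j$ with its sign effectively reversed. If coupler $j$ is antiferromagnetic, this removes the frustration from one cycle, so hub $j$ has lower energy than every hub of the even sector. One antiferromagnetic coupler therefore forces the ground space to be odd.

**Lemma 1.** *The $n$ qubits can be divided into at most $168k$ work qubits, $r=10^4k$ funnel qubits and some idle qubits, with the following properties. The only edges of $G$ among the work and funnel qubits are those of $\mathcal M$, and these join work qubits. The set $\Gamma$ can be identified with strings supported on the work qubits, so that the restriction of $H_D+sH_C$ to $\Gamma$ is $K$. The strings of the nodes do not depend on the $S_t$. Membership in $\Gamma$ is decidable in polynomial time from at most one entry of one $S_t$.*

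**Lemma 2.** *We have $\|K\|\le5\sqrt k$. If $\max_iw_i\ge1/(2n)$, then the ground space of $K$ is separated from the rest of the spectrum by at least $n^{-23}$. Its projector $P$ satisfies*

$$
\langle u|P|u\rangle=\langle v_x|P|v_x\rangle=p,\qquad\langle v_x|P|u\rangle=p\,\langle x|U|0^m\rangle
$$

*for all $x$, with some $p\ge n^{-23}$.*

These lemmas are proved in Appendices A and B.

**The cost function.** Write a string as $z=(z',z_F)$, where $z_F$ is its part on the funnel qubits. Define

$$
V_0(z)=\begin{cases}0,&z\in\Gamma,\\ \xi^{-8}\,\mathrm{dist}(z',u')+|z_F|,&z\notin\Gamma,\end{cases} \tag{2}
$$

where $\mathrm{dist}$ and $|\cdot|$ denote Hamming distance and weight. Theorem 2(a) follows from Lemma 1.

Appendix C proves Theorem 2(b) by following three stages of the evolution. The large term in Eq. (2) first pins $z'$ to $u'$. The funnel qubits then relax to zero, which brings the state to $u$. Last, the state passes through the ground space of $K$ to $v_{x_*}$.

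### 3.2 Sign-free protocols

Let $m=\lfloor k/3\rfloor$ and $N=2^m$. The Forrelation [13] of $f,g:\{0,1\}^m\to\{\pm1\}$ is

$$
\Phi(f,g)=N^{-3/2}\sum_{y,y'}f(y)(-1)^{y\cdot y'}g(y')\in[-1,1].
$$

We use the following result of Raz and Tal [14], specialized to depth three. See also Ref. [19].

**Lemma 3 (Raz and Tal).** *There are constants $c_1,c_2>0$ and, for all large $m$, a distribution $\mathcal D$ of pairs $(f,g)$ with two properties. First, $\mathbb E_{\mathcal D}\Phi\ge c_1/m$. Second, for every unbounded fan-in Boolean circuit of depth three and size $S$ in the $2N$ bits of $(f,g)$, the acceptance probabilities under $\mathcal D$ and under the uniform distribution differ by at most $c_2(\log S)^4/\sqrt N$.*

**The instances.** Let $\mathsf H$ be the Hadamard transform on $m$ qubits, and take

$$
U=\mathsf H\,\mathrm{diag}(g)\,\mathsf H\,\mathrm{diag}(f)\,\mathsf H .
$$

This circuit has $L=3m$ steps. Apply Theorem 2 with $\eta=n^{-2}$, and call the resulting function $V_0^{f,g}$ the *unmarked* cost.

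Draw $(f,g_0)\sim\mathcal D$ and an independent uniform $x_*\in\{0,1\}^m$. Set $g(y)=(-1)^{x_*\cdot y}g_0(y)$, so that $\langle x_*|U|0^m\rangle=\Phi(f,g_0)$. Obtain $V$ from $V_0^{f,g}$ by lowering the value at $v_{x_*}$ to $-\xi^6$.

Let $\mathcal P_0$ be this distribution, and let $\mathcal P$ be $\mathcal P_0$ conditioned on $\Phi(f,g_0)\ge n^{-2}$. By Lemma 3, this event has probability at least $c_1/m-n^{-2}=\Omega(1/m)$. Theorem 1(a) now follows from Theorem 2.

Hiding a checkable answer at an address found by Forrelation is the cheat sheet idea of Aaronson, Ben-David and Kothari [20]. A postselected algorithm could simply guess the address. We show that a gapped sign-free path must instead locate it through a thermal state of the *unmarked* problem, where a guess cannot be checked.

**Theorem 3.** *A sign-free protocol of size $R$ solves $V\sim\mathcal P$ with probability $O(R^{23}m^52^{-m/2})$.*

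Fix a protocol, and let $H'(s)$ be its Hamiltonian for the unmarked cost $V_0^{f,g}$. Let $\Pi_{s,x}$ project onto the basis states $y$ such that either the computation of row $y$ of $H'(s)$ queries $v_x$, or the first $n$ bits of $y$ equal $v_x$. Define

$$
B=I-\frac{H'(s)}{2R},\qquad T=12R^2(R+1),\qquad\rho_s=\frac{B^T}{\mathrm{Tr}\,B^T},\qquad W_{s,x}(f,g)=\mathrm{Tr}(\rho_s\Pi_{s,x}).
$$

The eigenvalues of $B$ lie in $[1/2,3/2]$, so $\rho_s$ is a density matrix. Each basis state belongs to at most $R+1$ of the projectors. Hence

$$
\sum_xW_{s,x}\le R+1. \tag{3}
$$

**Lemma 4.** *For every $s$, $\;\mathbb E_{\mathcal P_0}W_{s,x_*}=O(R^{16}m^4/\sqrt N)$.*

*Proof.* Fix $x$. We show that $W_{s,x}$ is an average of depth-three circuits.

By Theorem 2(a), row $y$ of $B$ is computed by a decision tree of depth at most $R$ in the bits of $(f,g)$. Its leaf determines the row, and also whether $\Pi_{s,x}$ contains $y$.

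A *history* is a sequence $y_1,\dots,y_T$ together with one leaf of the tree of each $y_i$, such that some input reaches all these leaves. A history has three attributes:

- a *condition*, the conjunction of at most $RT$ literals saying that these leaves are reached;
- a *weight* $B_{y_1y_2}B_{y_2y_3}\cdots B_{y_Ty_1}$, evaluated at these leaves;
- a *label*, equal to 1 if $\Pi_{s,x}$ contains $y_1$ and 0 otherwise.

A product around a closed walk is unchanged by diagonal unitary conjugation, so property 1 makes every weight non-negative. Discard the histories of weight zero. Expanding the traces shows that $W_{s,x}(f,g)$ is the weighted fraction with label 1 among the histories whose conditions hold at $(f,g)$.

Give each history an independent exponential random variable whose rate is its weight, and sort the histories by these variables. Within any fixed set of histories, each comes first with probability proportional to its weight. Thus $W_{s,x}(f,g)$ is the expected label of the first history whose condition holds.

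Fix an ordering and keep only the first occurrence of each condition. At most $(4N+1)^{RT}$ conditions $\tau_1,\tau_2,\dots$ remain. The label of the first satisfied one is

$$
\bigvee_{i:\ \text{label }1}\Big(\tau_i\wedge\bigwedge_{j<i}\neg\tau_j\Big).
$$

This is a depth-three circuit with $\log S=O(RTm)=O(R^4m)$.

Given $x_*=x$, the pair $(f,g)$ is a sample of $\mathcal D$ with a fixed set of bits negated. Negating bits preserves both this class of circuits and the uniform distribution. Lemma 3 therefore gives

$$
\mathbb E_{\mathcal P_0}[W_{s,x}\mid x_*=x]\le\mathbb E_{\rm uniform}W_{s,x}+O(R^{16}m^4/\sqrt N).
$$

Average over $x$ and use Eq. (3). ∎

The next lemma is a spectral counterpart of the hybrid argument of Ref. [21]. It does not assume that the unmarked path has a gap.

**Lemma 5.** *Let $s_j=j/(8R^2)$ and $\nu=1/(1000R^5)$. If $W_{s_j,x_*}\le\nu$ for all $1\le j\le8R^2$, then the protocol does not solve $V$.*

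*Proof.* Assume that $H^V(s)$ has gap at least $1/R$ for all $s$. Put

$$
e(s)=E_0(H'(s))-E_0(H^V(s)).
$$

We prove $e(s_j)\le1/(4R)$ by induction. Property 4 gives $e(0)=0$. If the claim holds at $s_{j-1}$, then property 2 gives $e(s_j)\le1/(2R)$.

Work at $s=s_j$, and write $\Pi=\Pi_{s,x_*}$ and $Y=H^V-H'$. A row outside $\Pi$ is computed without querying $v_{x_*}$, so it is the same for both costs. Since $Y$ is Hermitian, $Y=\Pi Y\Pi$. Also $\|Y\|\le2R$.

The eigenvectors of $H'$ with energy above $E_0(H')+1/(4R)$ have total weight in $\rho_s$ at most

$$
2^R\Big(1-\frac1{12R^2}\Big)^T\le\frac12 .
$$

Since $\mathrm{Tr}(\rho_s\Pi)\le\nu$, one of the remaining unit eigenvectors $\phi$ has $\|\Pi\phi\|\le\zeta:=\sqrt{2\nu}$. Its eigenvalue $E'$ satisfies

$$
E'\le E_0(H^V)+\frac3{4R},\qquad\|(H^V-E')\phi\|=\|Y\phi\|\le2R\zeta .
$$

Let $\psi$ be the ground state of $H^V$. Every excited energy of $H^V$ exceeds $E'$ by at least $1/(4R)$. So the component of $\phi$ orthogonal to $\psi$ has norm at most $8R^2\zeta\le1/2$, and $|\langle\psi|\phi\rangle|\ge1/2$. Projecting $(H^V-E')\phi$ onto $\psi$ now gives

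$$
e(s_j)\le E'-E_0(H^V)\le4R\zeta\le\frac1{4R}.
$$

This completes the induction. At $s=1$ the same estimates give

$$
\|\Pi\psi\|\le2(\zeta+8R^2\zeta)\le18R^2\zeta<R^{-1/2}.
$$

The projector $\Pi$ contains every basis state that outputs $v_{x_*}$. So the minimizer is obtained with probability less than $1/R$. ∎

*Proof of Theorem 3.* By Lemmas 4 and 5, Markov's inequality and a union bound, the protocol solves $V\sim\mathcal P_0$ with probability at most

$$
8R^2\nu^{-1}\cdot O(R^{16}m^4/\sqrt N)=O(R^{23}m^4/\sqrt N).
$$

Conditioning to obtain $\mathcal P$ costs a factor $O(m)$. ∎

*Proof of Theorem 1(b).* For $R\le2^{m/50}$ and large $m$, the bound of Theorem 3 is at most $2^{-m/50}$, and $m=\Omega(n)$.

For a classical algorithm with $R$ queries, fix its random bits and count its output as one more query. It behaves identically on $V$ and $V_0^{f,g}$ until it queries $v_{x_*}$. The indicator that it queries $v_x$ on the unmarked cost is a decision tree of depth at most $R+1$. These indicators satisfy Eq. (3), so the last step of Lemma 4 applies to them. The success probability under $\mathcal P$ is therefore $O(R^4m^5/\sqrt N)$. ∎

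### 3.3 Random catalysts

We now return to the catalyst ensembles of Ref. [1]. Let $\Delta$, $\Delta^{\text{(de-signed)}}$ and $\Delta^{\text{(shifted)}}$ denote the minimum gaps of the three paths.

**Corollary 1.** *Let $G$ be any 3-regular graph. Draw the $\alpha_{ij}$ independently and uniformly from $\{-1,1\}$, or from $[-1,1]$. There is a distribution of cost functions, independent of the $\alpha_{ij}$, such that with probability $1-2^{-\Omega(n)}$,*

$$
\Delta\ge\frac1{\mathrm{poly}(n)},\qquad\Delta^{\text{(de-signed)}}\le2^{-\Omega(n)},\qquad\Delta^{\text{(shifted)}}\le2^{-\Omega(n)}.
$$

*Proof.* Choosing an edge for an induced matching excludes at most 12 other edges. So a greedy choice gives $\mathcal M$ with exactly $k$ edges. The catalyst fails to be active with probability at most $((1+1/n)/2)^k$, and Theorem 1(a) gives the first bound.

For each fixed $\alpha$, the de-signed and shifted paths are sign-free protocols of size $R=\lfloor2^{cn}\rfloor$. Their final ground state is the minimizer, so they can fail only by having a gap below $1/R$. Apply Theorem 1(b). ∎

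Taking $G=\mathcal M$ in Theorem 1 gives a sharper statement for sparser catalysts.

**Corollary 2.** *Let the catalyst consist of between 1 and $\lfloor n/22000\rfloor$ disjoint couplers with $\alpha_e=\pm1$. With probability $1-2^{-\Omega(n)}$ over $V\sim\mathcal P$, the de-signed choice of signs has minimum gap $2^{-\Omega(n)}$, while every other choice has minimum gap at least $1/\mathrm{poly}(n)$.*

In particular, the separation holds for the catalyst $H_C=X_1X_2$.

### 3.4 Important caveats

Our cost functions are structured, non-local black boxes. The results make no claim about Max-Cut, and they are consistent with the theorems and numerical data of Ref. [1]. The polynomials in Theorem 2 have high degree, and we have not optimized them.

Theorem 3 concerns gapped evolution in the ground state. It does not restrict evolution through excited states, where stoquastic Hamiltonians are universal [17].

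Ref. [1] points out that a symmetry can make the relevant gap larger than the global one. Suppose that a stoquastic protocol commutes, for all $V$ and $s$, with a fixed group of permutations of the basis states. Then Theorem 3 also holds for the gap within the subspace of invariant vectors. To see this, insert the average over the group into $\rho_s$ and add a group element to each history. The weights in Lemma 4 remain non-negative, and the proof of Lemma 5 takes place inside the invariant subspace.

## 4 Conclusions and discussion

In the black-box model, non-stoquastic QAO is exponentially more powerful than stoquastic QAO. The advantage requires only a transverse field and one antiferromagnetic $XX$ coupler, and it survives a random choice of signs. So the generic superiority of de-signed paths suggested in Ref. [1] does not hold for all cost functions. Nor can it be restored by a better stoquastization: every sign-free protocol of subexponential size fails on our instances.

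A theorem in favor of de-signing along complete paths must therefore use properties of the cost function. Whether one holds for random local cost functions remains open. It would also be interesting to determine the best constant $c$ in Theorem 1.

## Appendix A: Embedding in the hypercube

Here we prove Lemma 1.

**Nodes.** Describe a node by the following logical bits: a one-hot encoding of $t$, the bits of $x$ and $\sigma$, and one-hot encodings of $j$ and $i$. An absent index is encoded by zeros. Call the bits encoding $i$ the *tip bits*. There are $2L+m+1+5k\le9k$ logical bits. Store each of them twice, in a pair of qubits. For $i\le|\mathcal M|$, store the $i$-th tip bit on the endpoints of $e_i$.

**Links.** The *type* of a link is the set of logical bits it changes, together with their initial values. Links between ports have at most 9 types per step. Links from ports to hubs have $k$ types, and links from tips have $6k$. So there are at most $25k$ types. Give each type six *flag* qubits of its own, which are zero at every node. This makes at most $168k$ work qubits.

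Suppose a link changes $q$ logical bits, where $1\le q\le4$, and put $\ell=7-q$. Starting at its initial node, perform these single-qubit flips:

1. Turn on flags 1 and 2 of its type.
2. Flip the first copies of the $q$ bits.
3. Turn on flag 3.
4. Flip the second copies of the $q$ bits.
5. Turn on flags $4,\dots,\ell$ in order.
6. Turn off flags $1,\dots,\ell$ in order.

This reaches the final node in $2q+2\ell=14$ flips.

**Choice of qubits.** Remove the endpoints of $\mathcal M$ and their neighbors, which are at most $2dk$ qubits. The rest of $G$ contains an independent set of size at least $(n-2dk)/(d+1)\ge10998k$. Take the other work qubits and the funnel qubits from this set.

**No unwanted matrix elements.** Two strings of $\Gamma$ can be coupled by $H_D+sH_C$ only if they differ in exactly one qubit, or in exactly the two copies of one tip bit. The matrix elements in these cases are $-1$ and $w_i$. We check all pairs of vertices. The check also shows that distinct vertices have distinct strings.

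- *Two nodes.* They differ in an even number of qubits. They differ in just one tip bit exactly when they are a hub and one of its own tips.
- *A node and an interior vertex of a link.* They differ in a flag. They are coupled only if exactly one flag is on and all other qubits agree. This happens only at the two ends of the link.
- *Interior vertices of links of different types.* They differ in at least two flags.
- *Interior vertices of different links of the same type.* The initial nodes differ in logical bits that neither link changes. This difference is not a single tip bit, because no link starts at a hub. It persists along both links, so the vertices are not coupled.
- *Interior vertices of one link with the same flags.* They differ only in first copies or only in second copies, and the number of differences is their distance along the link.
- *Interior vertices of one link with different flags.* The sets of raised flags are prefixes and suffixes of $\{1,\dots,\ell\}$, and two of them differ in one element only if they occur consecutively. No other qubit is flipped twice. So the vertices are coupled only if they are consecutive.

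The restriction of $H_D+sH_C$ to $\Gamma$ is therefore $K$.

**Membership.** A string with no raised flag lies in $\Gamma$ exactly when it encodes a node. Otherwise its flags determine a type, and its remaining bits determine the only possible initial node. One checks that a link of this type starts there and passes through the string. Only links between ports depend on the $S_t$, and the existence of each depends on one entry of one $S_t$. ∎

## Appendix B: Spectrum of the signed graph

Here we prove Lemma 2. Every vertex has degree at most $8k+1$, every edge has an endpoint of degree at most 2, and all matrix elements have magnitude at most 1. The spectral radius of a graph is at most the maximum of $\sqrt{\deg y\,\deg y'}$ over its edges $\{y,y'\}$. Hence $\|K\|\le\sqrt{16k+2}\le5\sqrt k$.

Now assume $w_{\max}:=\max_{j\le k}w_j\ge1/(2n)$. We take Schur complements of $K+E$ for $2\sqrt k\le E\le3\sqrt k$. Recall that $k=\Theta(n)$. In this appendix, primes denote derivatives in $E$.

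**Eliminating links.** Let $A_{13}$ be the adjacency matrix of a path on 13 vertices, and set

$$
a=\langle1|(E-A_{13})^{-1}|1\rangle,\qquad b=\langle1|(E-A_{13})^{-1}|13\rangle .
$$

Expanding in powers of $1/E$ gives

$$
a=\frac{1+o(1)}E\ge\frac1E,\qquad b=\frac{1+o(1)}{E^{13}}=\Theta(n^{-13/2}),\qquad a'=O(1/n),\qquad b'=O(b/\sqrt n).
$$

Eliminating the interior of a link subtracts $a$ from the diagonal entry at each end, and subtracts $b$ from the entry joining the ends.

**Eliminating tips and hubs.** Work in the sector where flipping $\sigma$ has eigenvalue $\tau=\pm1$. Tip $i$ of hub $j$ now has diagonal entry $E-a>0$, and its coupling to the hub is $w_i-b\tau^{\delta_{ij}}$. After the tips are eliminated, hub $j$ has diagonal entry

$$
D_j^\tau=E-(4k+1)a-\frac1{E-a}\sum_{i=1}^{4k}\big(w_i-b\tau^{\delta_{ij}}\big)^2 .
$$

All these functions have derivative $O(1)$. The even one, $D^+$, does not depend on $j$, and

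$$
D_j^-=D^+-\frac{4bw_j}{E-a}. \tag{4}
$$

Let $D_{\min}=\min_jD_j^-$, which is less than $D^+$. It is negative at $E=2\sqrt k$, because there $(4k+1)a>E$. At $E=3\sqrt k$ it is at least $(1/3-o(1))\sqrt k$. Let $E_c$ be its largest zero between these points.

For $E>E_c$, all the $D_j^\tau$ are positive and we may eliminate the hubs. The Schur complement on the ports is

$$
\Sigma_\tau(E)=E-(k+4)a-g_\tau-bA_\tau,\qquad g_\tau=\sum_{j=1}^k\frac{b^2}{D_j^\tau}.
$$

Here $A_\tau$ is the adjacency matrix of the 4-regular graph of links between ports, restricted to sector $\tau$.

**The even sector.** For $E>E_c$, Eq. (4) gives $D^+\ge4bw_{\max}/E$. Thus

$$
g_+\le\frac{kbE}{4w_{\max}}=O(n^{-4}).
$$

Since $\|A_+\|\le4$, we get $\Sigma_+(E)\ge(3/2-o(1))\sqrt k>0$. By Observation 1, the even sector has no eigenvalue at or below $-E$.

**The odd sector.** By the definition of the links,

$$
A_-=\sqrt2\sum_{t=1}^{2L}\big(|t\rangle\langle t-1|\otimes U_t+\text{h.c.}\big).
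$$

Since $U_{2L}\cdots U_1=I$, conjugation by $\sum_t|t\rangle\langle t|\otimes U_t\cdots U_1$ turns $A_-$ into $2^m$ copies of $\sqrt2$ times the adjacency matrix of a $2L$-cycle. Its largest eigenvalue is $2\sqrt2$ and the next is $2\sqrt2\cos(\pi/L)$. The top eigenspace $\mathcal H$ has dimension $2^m$ and consists of the history states

$$
\frac1{\sqrt{2L}}\sum_{t=0}^{2L-1}|t\rangle\otimes U_t\cdots U_1|\phi\rangle\otimes|-\rangle . \tag{5}
$$

On $\mathcal H$, the matrix $\Sigma_-$ acts as the scalar

$$
\chi(E)=E-(k+4)a-g_--2\sqrt2\,b .
$$

On $\mathcal H^\perp$ it is at least $\chi+\Omega(b/L^2)\ge\chi+\Omega(n^{-17/2})$.

The function $\chi$ tends to $-\infty$ as $E\downarrow E_c$ and is positive at $3\sqrt k$. Let $E_*$ be a zero between them. There $g_-\le3\sqrt k$, so

$$
D_{\min}(E_*)\ge b^2/g_-=\Omega(n^{-27/2}).
$$

On the interval $[E_*-n^{-23},E_*]$, each $D_j^-$ therefore stays above half its value at $E_*$. So this interval lies above $E_c$, and on it $g_-=O(\sqrt n)$ and

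$$
|\chi'|=O\big(1+g_-/D_{\min}\big)=O(n^{14}).
$$

At $E=E_*-n^{-23}$ we thus have $\chi\ge-O(n^{-9})$, and $\Sigma_-$ is positive on $\mathcal H^\perp$. By Observation 1, $K$ has at most $2^m$ eigenvalues below $-E_*+n^{-23}$. Since $\chi(E_*)=0$, the eigenvalue $-E_*$ accounts for all of them. This proves the claimed separation.

**Overlaps.** By Observation 1, each $\psi\in\mathcal H$ extends to a ground state of $K$. Differentiating the Schur complement shows that this extension has squared norm

$$
\langle\psi|\Sigma_-'(E_*)|\psi\rangle=Z\|\psi\|^2,\qquad Z=\chi'(E_*)=O(n^{14}).
$$

So the restriction of $P$ to the ports is $1/Z$ times the projector onto $\mathcal H$. Eq. (5) then gives the stated overlaps, with $p=1/(4LZ)=\Omega(n^{-15})$. ∎

## Appendix C: The gap along the path

Here we prove Theorem 2(b). At $s=1$ the gap is $\xi^6$. For $s<1$, put

$$
\gamma=\frac s{1-s},\qquad h=(1+\gamma)H(s)=H_D+sH_C+\gamma H_P,\qquad v=v_{x_*},\qquad\mu=\gamma\xi^6 .
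$$

### C.1 The funnel

On the funnel qubits, let $F=\sum_i(-X_i+\gamma|1\rangle\langle1|_i)$ and $\Pi_0=|0^r\rangle\langle0^r|$. (The same product Hamiltonian serves as a clock in Ref. [12].) Diagonalizing each qubit gives $F=e_F+\omega\mathcal N$, where $\mathcal N$ counts excited qubits and

$$
\omega=\sqrt{4+\gamma^2},\qquad e_F=-\frac{2r}{\omega+\gamma}\in\Big[-\frac{2r}\omega,-\frac r\omega\Big].
$$

In the state $|0^r\rangle$, the qubits are excited independently, each with probability

$$
\vartheta=\frac2{\omega(\omega+\gamma)}\in[\omega^{-2},2\omega^{-2}].
$$

For this binomial distribution,

$$
\langle0^r|(\mathcal N+1)^{-1}|0^r\rangle\le\frac1{(r+1)\vartheta}\le\frac{\omega^2}r .
$$

The Cauchy–Schwarz inequality then gives $\Pi_0\le(\omega^2/r)(\mathcal N+1)$. Hence

$$
F-\kappa\Pi_0\ge e_F-\frac\omega4+\frac{3\omega}4\mathcal N\qquad\text{whenever }0\le\kappa\omega\le r/4. \tag{6}
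$$

### C.2 First stage: $\gamma\le n^{-2}$

Drop the terms $sH_C$, $\gamma|z_F|$ and $-\mu|v\rangle\langle v|$ from $h$, and call the result $h_1$. The dropped terms have total norm $O(1/n)$.

Let $F_0$ be $F$ at $\gamma=0$, for which $\omega=2$ and $e_F=-r$. On the work and idle qubits, let

$$
J=-\sum_iX_i+\gamma\xi^{-8}\,\mathrm{dist}(z',u').
$$

This is a sum of one-qubit terms, each with negative ground energy and gap at least 2. Write $e_J$ for its ground energy and $P_J$ for its ground state projector. Then

$$
h_1=J\otimes(I-\Pi_0)+\tilde J\otimes\Pi_0+F_0,
$$

where $\tilde J$ is $J$ with the potential removed on $\Gamma$.

The idle qubits are zero on $\Gamma$, so $\tilde J$ retains their full potential. Discarding the rest of its potential shows $\tilde J\ge e_J-168k$. Using Eq. (6) with $\kappa=168k+2$,

$$
\begin{aligned}
h_1&\ge e_J+2(I-P_J)+F_0-(168k+2)\Pi_0\\
&\ge e_J-r-\tfrac12+2(I-P_J)+\tfrac32\mathcal N .
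\end{aligned}
$$

So $E_1(h_1)\ge e_J-r+1$. Since $h_1\le J+F_0$, we also have $E_0(h_1)\le e_J-r$. By Weyl's inequality, $h$ has gap at least $1/2$.

### C.3 Restriction to low-cost strings

For the rest of the proof, $\gamma\ge n^{-2}$. Let $\Lambda$ be the union of $\Gamma$ and the subcube $\{z:z'=u'\}$. These two sets meet only at $u$. By Lemma 1, no matrix element joins their other points. So the restriction of $h$ to $\Lambda$ is

$$
h_\Lambda=K+F-\mu|v\rangle\langle v| ,
$$

where $K$ acts on $\Gamma$, $F$ acts on the subcube, and both are extended by zero.

Outside $\Lambda$ the cost is at least $\xi^{-8}$, and $\|H_D+sH_C\|\le(d+1)n$. Apply Observation 2 with $\kappa=\gamma\xi^{-8}/2$. The block outside $\Lambda$ remains non-negative, and $E_0(h)\le E_0(h_\Lambda)$. Therefore

$$
\mathrm{gap}(h)\ge\min\big\{\mathrm{gap}(h_\Lambda)-O(n^2\xi^8/\gamma),\ -E_0(h_\Lambda)\big\}. \tag{7}
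$$

### C.4 Second stage: $\gamma\ge n^{-2}$ and $\omega\le4\sqrt r$

Take $\kappa=6\sqrt k\ge\|K\|+\mu$. Then

$$
h_\Lambda\ge(F-\kappa\Pi_0)\oplus(-\kappa),
$$

where the second block acts on $\Gamma\setminus\{u\}$. Since $\kappa\omega\le2400k\le r/4$, Eq. (6) gives $E_1(F-\kappa\Pi_0)\ge e_F+1$. Also $e_F\le-25\sqrt k$, so $-\kappa\ge e_F+1$.

Hence $E_1(h_\Lambda)\ge e_F+1$, while the ground state of $F$ shows $E_0(h_\Lambda)\le e_F$. By Eq. (7), $h$ has gap at least $1/2$.

### C.5 Third stage: $\omega\ge4\sqrt r$

Now $\gamma\ge1$, so $s\ge1/2$, and Lemma 2 applies because the catalyst is active.

**The funnel becomes a well at $u$.** The ground state of $F$ has weight $(1-\vartheta)^r\ge7/8$ on $|0^r\rangle$. So the restriction $F^\perp$ of $F$ to the other strings satisfies

$$
F^\perp\ge e_F+\tfrac78\omega\ge\omega/4 .
$$

These strings couple to $u$ through a vector $y$ with $\|y\|^2=r$. Eliminating them at an energy $E\le0$ leaves $K_{\lambda(E)}-E$, where

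$$
K_\lambda=K-\lambda|u\rangle\langle u|-\mu|v\rangle\langle v|,\qquad\lambda(E)=\langle y|(F^\perp-E)^{-1}|y\rangle .
$$

The bound on $F^\perp$ gives

$$
0\le\lambda(E)\,\mu\le\frac{4r}\omega\gamma\xi^6\le4r\xi^6,\qquad0\le\frac{d\lambda}{dE}\le\frac{16r}{\omega^2}\le1. \tag{8}
$$

**Two wells.** We claim that $K_\lambda$ has gap at least $\xi\max(\lambda,\mu)/2$ whenever $\lambda\ge0$ and $\lambda\mu\le4r\xi^6$. The argument is symmetric in the two wells, so assume $\lambda\ge\mu$. For this claim, measure energies from the ground energy of $K$. By Lemma 2, the excited energies of $K$ are at least $\xi$, and $p\ge p\eta\ge\xi$.

Suppose first that $\mu\le p\lambda/2$. The trial state $P|u\rangle$ gives $E_0(K_\lambda)\le-p\lambda$. Interlacing for the rank-one well at $u$ gives $E_1(K_\lambda)\ge-\mu$. The gap is at least $p\lambda/2$, as claimed.

Otherwise $\lambda^2\le2\lambda\mu/p\le8r\xi^5$, so $\lambda\le\xi^2/16$. Let $\nu_1\ge\nu_2\ge0$ be the two largest eigenvalues of $P(\lambda|u\rangle\langle u|+\mu|v\rangle\langle v|)P$. With $\beta=\langle x_*|U|0^m\rangle$, they are the eigenvalues of the Gram matrix

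$$
p\begin{pmatrix}\lambda&\beta\sqrt{\lambda\mu}\\\beta\sqrt{\lambda\mu}&\mu\end{pmatrix}.
$$

Therefore

$$
\nu_1-\nu_2=p\sqrt{(\lambda-\mu)^2+4\lambda\mu\beta^2}\ge p|\beta|(\lambda+\mu)\ge\xi\lambda .
$$

Apply Observation 2 to the blocks $P$ and $I-P$, with $\kappa=\xi/2$. The off-diagonal block has norm at most $2\lambda$, and the second diagonal block is at least $\xi-2\lambda\ge\kappa$. So

$$
E_1(K_\lambda)\ge-\nu_2-8\lambda^2/\xi\ge-\nu_2-\xi\lambda/2 .
$$

Since $E_0(K_\lambda)\le-\nu_1$, the claim follows.

**Conclusion.** Let $E_0=E_0(h_\Lambda)$. The trial state $|v\rangle$ shows $E_0\le-\mu$. By Observation 1, $E_0$ is also the ground energy of $K_{\lambda(E_0)}$.

Put $E=E_0+\xi\mu/4\le0$. The claim and Eq. (8) give

$$
E_1(K_{\lambda(E)})\ge E_1(K_{\lambda(E_0)})-\xi\mu/4\ge E .
$$

By Observation 1, $h_\Lambda$ has at most one eigenvalue below $E$. Its gap is thus at least $\xi\mu/4=\gamma\xi^7/4$. By Eq. (7), the gap of $h$ is at least $\gamma\xi^7/8$.

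Finally, divide by $1+\gamma$. The gap of $H(s)$ is $\Omega(n^{-1/2})$ in the first two stages, and at least $\xi^7/16$ in the third. This proves Theorem 2. ∎
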